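\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathcal B}
\newcommand{\VV}{\mathcal V}
\newcommand{\GG}{\mathbf G}
\newcommand{\KK}{\mathbf K}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Qf}{Q_{\mathrm{far}}}
\newcommand{\Qn}{Q_{\mathrm{near}}}

\begin{document}
\title[Extension Theorems]{Extension theorems for spheres over local fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Stein's restriction conjecture, apart from its boundary line, over the local field $\F_q((t))$ in every dimension. The result covers spheres, paraboloids, and all other algebraic hypersurfaces with non-vanishing curvature. For spheres and paraboloids the constants do not depend on $q$, so the same estimates hold uniformly over the rings $\F_q[t]/(t^m)$. The main step bounds the $L^2$ norm of the extension operator on a finite set by the degree of a power series vanishing on that set. We prove it by writing the Fourier kernel as a matrix of intersection numbers and applying the hard Lefschetz theorem.
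\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a compact hypersurface in $\mathbb R^d$ with non-vanishing Gaussian curvature. Stein's restriction conjecture predicts that $f\mapsto\widehat{fd\sigma}$ maps $L^p(S,d\sigma)$ to $L^r(\mathbb R^d)$ when
\begin{equation}\label{range}
r>\frac{2d}{d-1}\quad\mbox{and}\quad r>\frac{p(d+1)}{(p-1)(d-1)},
\end{equation}
and also when the second inequality is an equality. See \cite{OAI} and the introduction of \cite{Wa} for the Euclidean results announced in 2026.

Mockenhaupt and Tao \cite{MT} posed the problem over a finite field $\F_q$. For spheres, Iosevich and Koh obtained the Tomas--Stein range $r\ge(2d+2)/(d-1)$ in \cite{IK08}. In \cite{IK10} they improved the exponent $p$ at $r=4$ in even dimensions, and conjectured that $r$ can be lowered to $2d/(d-1)$. The sharp $L^4$ estimate was found in \cite{IKLPS}, and Pham and Xue \cite{PX} recently proved the sharp $L^2$ estimate, $r\ge(2d+4)/d$, in even dimensions. For the paraboloid in three dimensions, Lewko \cite{Le} reached $r>10/3$ over prime fields in which $-1$ is not a square.

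A finite field has only one scale. Hickman and Wright \cite{HW} studied restriction over rings of integers modulo $N$ and its relation to local fields. There the Euclidean Knapp and Kakeya phenomena reappear, and the expected range is again Stein's. The Kakeya conjecture over non-archimedean local fields was proved by Arsovski \cite{Ar} and Salvatore \cite{Sa}, by extensions of Dvir's method \cite{Dv}. We know of no published proof of the restriction conjecture over such a field in any dimension $d\ge3$. In this paper we prove the range (\ref{range}) in every dimension, over every local field of positive characteristic.

We first fix notation. Let $\F_q$ have characteristic $p_0$, and put
\[K=\F_q((t)),\qquad \OO=\F_q[[t]],\qquad |t|=q^{-1}.\]
Vectors carry the maximum norm, and Haar measure gives $\OO$ mass one. Fix a non-trivial additive character $\psi$ of $\F_q$ and put $\chi(x)=\psi(\res x)$, where $\res x$ is the coefficient of $t^{-1}$. We write $n=d-1$ and $\xi=(\underline\xi,\xi_d)$.

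Let $S$ be a compact open set of smooth $K$-points of an algebraic hypersurface in $K^d$. Locally, after a permutation of coordinates, $S$ is a graph $\xi_d=\varphi(\underline\xi)$ with $|\nabla\varphi|\le1$. Its surface measure is then $d\sigma=d\underline\xi$, and non-vanishing curvature means that $\det\nabla^2\varphi\ne0$. We set
\[\widehat{fd\sigma}(x)=\int_S\chi(-x\cdot\xi)f(\xi)\,d\sigma(\xi),\qquad x\in K^d.\]
If $S\subset\OO^d$, this is a function on the discrete group $\Gamma=(K/\OO)^d$, and its $L^r(K^d)$ norm is its $\ell^r(\Gamma)$ norm. For odd $q$, the main examples are
\begin{equation}\label{quadrics}
S_j=\{\xi\in\OO^d:\xi_1^2+\dots+\xi_d^2=j\},\qquad \{\xi\in\OO^d:\xi_d=\mathcal Q(\underline\xi)\},
\end{equation}
where $|j|=1$ and $\mathcal Q$ is a quadratic form over $\OO$ with unit discriminant.

\subsection{Statement of the main result}
Let $R^*(p\to r)$ be the norm of the map $f\mapsto\widehat{fd\sigma}$ from $L^p(S,d\sigma)$ to $L^r(K^d)$.

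\begin{theorem}\label{main}
Let $d\ge2$, and suppose that $S$ has non-vanishing curvature. If $p$ and $r$ satisfy \eqref{range}, then
\[R^*(p\to r)<\infty.\]
For the spheres and paraboloids in \eqref{quadrics}, the bound depends only on $d$, $p$ and $r$.
\end{theorem}

Taking $f$ constant on residue classes modulo $t^m$ gives the following.

\begin{corollary}\label{rings}
Let $q$ be odd and $\mathcal R=\F_q[t]/(t^m)$. Let $S\subset\mathcal R^d$ be the reduction of one of the sets in \eqref{quadrics}. In the range \eqref{range},
\[\Big(\sum_{x\in\mathcal R^d}\Big|\frac1{|S|}\sum_{\xi\in S}\chi(-t^{-m}x\cdot\xi)f(\xi)\Big|^r\Big)^{1/r}\le C_{d,p,r}\Big(\frac1{|S|}\sum_{\xi\in S}|f(\xi)|^p\Big)^{1/p}.\]
\end{corollary}

The case $m=1$ is the setting of \cite{IK10}.

\begin{remark}
The range (\ref{range}) is sharp except for the line on which its second inequality becomes an equality. We prove nothing on that line. We also do not treat $\mathbb Q_p$, because our proof uses that $K$ is a completion of the function field of a curve.
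\end{remark}

\subsection{Outline of this paper}
Section 2 records the necessary conditions, and Section 3 collects our tools. In Section 4 we deduce Theorem \ref{main} from an $L^2$ estimate, Theorem \ref{key}. The polynomial method used there is that of Arsovski and Salvatore, combined with the averaging argument of Ellenberg, Oberlin and Tao \cite{EOT}.

Sections 5 and 6 prove Theorem \ref{key}. We construct a variety with one cycle for each frequency and one for each point, so that the cycles meet with intersection numbers $\pm\chi(x\cdot\xi)$. We then show that the intersection matrix stays positive after the contribution of a distant region is removed. Bounding character sums by the positivity of an intersection form is Weil's idea. Obtaining positivity from the hard Lefschetz theorem by varying an ample class is familiar from \cite{dCM}.

\section{Necessary conditions for $R^*(p\to r)<\infty$}\label{nec}

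A \emph{patch} is a non-empty set
\[S_P=\{\xi\in\OO^d:P(\xi)=0,\ |\partial_dP(\xi)|=1\},\qquad P\in\OO[\xi_1,\dots,\xi_d].\]
Its normal vector at $\xi$ is $(v(\xi),1)$, where $v_i=\partial_iP/\partial_dP\in\OO$. By Hensel's lemma, a residue class modulo $t^m$, $m\ge1$, that meets $S_P$ does so in a set of measure $q^{-mn}$. Every $S$ is a finite union of affine images of patches, as one sees by magnifying a neighbourhood of each point. It is therefore enough to test patches.

Plancherel's theorem gives $\sum_{x\in\Gamma,\,|x|\le q^m}|\widehat{d\sigma}(x)|^2=q^m\sigma(S_P)$. By H\"older's inequality, for $r\ge2$ and $m\ge2$,
\[\sum_{|x|=q^m}|\widehat{d\sigma}(x)|^r\gtrsim q^{m(d-(d-1)r/2)}.\]
Summing in $m$ shows that $r>2d/(d-1)$ is necessary.

Next let $f$ be the characteristic function of a cap $|\xi-\xi_0|\le q^{-m}$. Then $|\widehat{fd\sigma}|=q^{-mn}$ on the tube $|x_d|\le q^{2m}$, $|\underline x-x_dv(\xi_0)|\le q^m$, which has $q^{m(d+1)}$ points. Hence $r\ge p(d+1)/((p-1)(d-1))$ is necessary.

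\section{Results on the Carlitz module and on \'etale cohomology}

Let $\mathbf k$ be an algebraically closed field of infinite transcendence degree over $\F_q$. Let $\mathbf C$ be the completed algebraic closure of $\mathbf k((t))$, and let $\bar K\subset\mathbf C$ be the algebraic closure of $K$, with ring of integers $\bar\OO$. An element is called \emph{algebraic} if it is algebraic over $\F_q(t)$. Such elements are dense in $\bar K$.

Discs are taken in $\mathbf C$ and have radii in $q^{\mathbb Q}$. We use the non-archimedean theorems of Weierstrass, Rouch\'e and Runge (see \cite{FvdP}). We need the last in this form: a function that is constant on each of finitely many disjoint closed discs is a uniform limit of polynomials on their union.

\subsection{The Carlitz module}
We recall some standard facts (see \cite{LT,Go}). There are $\F_q$-linear series $[v](T)\in\OO[[T]]$, for $v\in\OO$, that make the open unit disc an $\OO$-module, with $[c]T=cT$ for $c\in\F_q$ and $[t]T=tT+T^q$. If $v=\sum v_it^i$, then $[v]$ reduces modulo $t$ to $\langle v\rangle=\sum v_iT^{q^i}$. In particular,
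\begin{equation}\label{ordv}
\ord_T(\langle v\rangle-\langle v'\rangle)=1/|v-v'|.
\end{equation}
There is an $\OO$-linear isomorphism $e$ from $K/\OO$ onto the torsion submodule. If $|x|=q^i>1$, then $|e(x)|=\tau_i$, where $\tau_1^{q-1}=|t|$ and $\tau_{i+1}^q=\tau_i$.

The logarithm $\log T=T+\cdots$ is an $\F_q$-linear series converging on the open unit disc. It satisfies $\log([v]T)=v\log T$, and its zeros are the torsion points. So if $\tau_m<\tau<\tau_{m+1}$ and $\D=\{|T|\le\tau\}$, then $\log$ makes $\D$ an \'etale Galois cover of a closed disc, with group $e(t^{-m}\OO)$.

\begin{lemma}\label{AS}
There are a non-zero constant multiple $u(T)$ of $\log T$ and an $\F_q$-linear analytic function $\phi$ on $\D$ such that
\[\phi^q-\phi=u,\qquad \phi(e(x))=\res x\quad\mbox{for }x\in t^{-m}\OO.\]
The radius $\rho$ of the disc $u(\D)$ satisfies $q^{m-1}\le\rho<q^m$.
\end{lemma}

\begin{proof}
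Choose an $\F_q$-linear polynomial $\phi_0$ with the required values at the torsion points. Then $\phi_0^q-\phi_0$ is invariant under the Galois group, so it equals $\sum c_i(\log T)^{q^i}$. A tail $h$ of this series with $\sup|h|<1$ equals $g^q-g$, where $g=-\sum_{i\ge0} h^{q^i}$. Each remaining term differs from $c_i^{1/q^i}\log T$ by $g^q-g$, with $g$ an $\F_q$-linear polynomial in $\log T$. Subtracting all these $g$ from $\phi_0$ gives $\phi$. Since $\phi$ is not constant, $u\ne0$.

If $q^{1-m}\rho<1$, the reduction of $\phi([t^{m-1}]T)$ takes values in $\F_q$, and so it is constant on $\D$. But it is $0$ at $T=0$ and $1$ at $T=e(t^{-m})$. Hence $\rho\ge q^{m-1}$. Finally, $\phi([t^m]T)$ is Galois invariant, so it is an analytic function of $u$ on $|u|\le\rho$. Its expansion must be $-\sum_{i\ge0}(t^mu)^{q^i}$, which forces $\rho<q^m$.
\end{proof}

\subsection{\'Etale cohomology}
We use coefficients $\bar{\mathbb Q}_\ell\cong\mathbb C$ and omit Tate twists. Cohomology is taken over an algebraic closure of the ground field. For a regular function $\Phi$, let $\LL(\Phi)$ be the Artin--Schreier sheaf attached to $\psi$ and $z^q-z=\Phi$. A solution $z$ of this equation trivializes $\LL(\Phi)$, and changing $z$ by $c\in\F_q$ changes the trivialization by $\psi(c)$.

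Let $\LL$ be such a sheaf on a dense open subset of a variety $V$. We normalize the intersection complex $IC_V$ to be generically $\LL$ in degree zero. If $\LL$ is defined on all of $V$, there is a canonical map $\LL\to IC_V$. We use two theorems of \cite[\S\S5.3--5.4]{BBD}, which rest on \cite{De}. They hold over any algebraically closed field of characteristic $p_0$ by spreading out.

\begin{itemize}
\item[(D)] If $g:V'\to V$ is proper, then $Rg_*IC_{V'}$ is a direct sum of shifted simple perverse sheaves. If $g$ is also birational, it is the sum of $IC_V$ and a complex supported where $g$ is not an isomorphism.
\item[(HL)] If $V$ is projective of dimension $\nu+1$ and $L$ is an ample $\mathbb Q$-divisor, then $L:IH^\nu(V,\LL)\to IH^{\nu+2}(V,\LL)$ is an isomorphism.
\end{itemize}

Let $U$ be smooth. A class in $H^*(U,\LL)$ is \emph{pure} if it comes from the intersection cohomology of a compactification. By (D), the choice of compactification does not matter.

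\begin{lemma}\label{fixed}
Let $\mathcal T$ be a smooth variety with a dominant map to an affine space, whose geometric generic fibre $U$ is smooth. Then every pure, Galois invariant class in $H^*(U,\LL)$ comes from $H^*(\mathcal T,\LL)$.
\end{lemma}

\begin{proof}
Let $\bar{\mathcal T}$ be a relative compactification. By (D), the intersection cohomology of its geometric generic fibre is a semisimple Galois module. So the class lifts to an invariant class there. By (D) again, that class comes from $IH^*(\bar{\mathcal T},\LL)$. Now restrict to $\mathcal T$.
\end{proof}

Let $W$ be smooth of dimension $n$, and let $a:W\to\A^n$ be \'etale with $a^{-1}(0)=\{o\}$. Put $\LL=\LL(a\cdot b)$ on $W\times\A^n$, and let $\mathrm{pr}$ be the projection to $W$. By orthogonality, $R\mathrm{pr}_!\LL$ is a skyscraper sheaf at $o$, in degree $2n$. Its canonical generator defines a class $\theta\in H^{2n}_c(W\times\A^n,\LL)$, whose restriction to $\{a=0\}$ has trace $1$. We write $[Z]$ for the class of a subvariety $Z$ on which the sheaf has been trivialized.

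\begin{lemma}\label{flat}
The image of $\theta$ in cohomology with supports in $\{a=0\}$ is $(-1)^n[a=0]$.
\end{lemma}

\begin{proof}
By purity the image is $c[a=0]$ for some constant $c$, and we may take $W=\A^n$. Pairing with classes in $H^{2n}(\A^{2n},\LL^{-1})$ gives $\langle\theta,[a=0]\rangle=1$ and $\langle\theta,[b=0]\rangle=c$. If $n=1$, the class $[a=0]+[b=0]$ is the pull-back under $ab$ of a class in $H^2(\A^1,\cdot)=0$. The K\"unneth formula then gives $[b=0]=(-1)^n[a=0]$ for all $n$.
\end{proof}

\section{Overview of the proof of Theorem \ref{main}}

For $G\in\bar\OO[[T_1,\dots,T_d]]$ with reduction $\bar G$, and for $v\in\OO^n$, put
\[\ord_vG=\ord_T\bar G(\langle v_1\rangle,\dots,\langle v_n\rangle,T).\]
This counts the zeros of $G$ on any Carlitz line in the direction $(v,1)$. The following theorem is proved in Sections \ref{aux} and \ref{pos}. It needs no curvature.

\begin{theorem}\label{key}
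Let $S_P$ be a patch with $\deg P\le\delta$, where $\delta\ge2$. Let $E\subset\Gamma$ be finite, and let $G\in\bar\OO[[T_1,\dots,T_d]]$ vanish on $e(E)$. Suppose that $\ord_{v(\xi)}G\le D$ for all $\xi$ in a compact open set $\Omega\subset S_P$. Then for every $f$ supported in $\Omega$,
\[\sum_{x\in E}|\widehat{fd\sigma}(x)|^2\le\delta D\,\|f\|_{L^2(d\sigma)}^2.\]
\end{theorem}

\begin{lemma}\label{poly}
Let $E\subset\Gamma$ be finite and non-empty, and let $\Sigma\subset\OO^n$ be compact open of measure $\mu>0$. There is a series $G$ vanishing on $e(E)$ such that
\[\ord_vG\le C_d(|E|/\mu)^{1/d}\ln(2|E|/\mu)\]
on a compact open subset of $\Sigma$ of measure at least $\mu/8$.
\end{lemma}

\begin{proof}
By random choice there are $w_1,\dots,w_J\in\OO^n$, with $J=\lceil1/\mu\rceil$, such that $\bigcup(\Sigma+w_j)$ has measure at least $1/2$. Let
\[E'=\{(\underline x+x_dw_j,x_d):x\in E,\ j\le J\},\qquad D_0=\lfloor|E'|^{1/d}\rfloor.\]
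Some non-zero polynomial $G'$, of degree at most $D_0$ in each variable, vanishes on $e(E')$. Scale it so that its largest coefficient has absolute value one.

Put $g_n=\bar G'$, and let $g_{i-1}$ be a non-zero coefficient of $g_i$ as a polynomial in $T_i$. Then $g_0$ is a non-zero polynomial in $T=T_d$, of order at most $D_0$. Choose $v_1,\dots,v_n$ at random, one at a time, and substitute $T_i=\langle v_i\rangle$. Factoring $g_i$ in the variable $T_i$ over an algebraic closure of $\bar\F_q((T))$ gives, by Gauss's lemma,
\[\ord_Tg_i\le\ord_Tg_{i-1}+\sum_\beta\ord_T(\langle v_i\rangle-\beta).\]
Here $\beta$ runs over at most $D_0$ integral roots, which do not depend on $v_i$.

By (\ref{ordv}), each summand is at least $\lambda$ with probability at most $1/\lambda$. So with probability at least $7/8$, none of the at most $nD_0$ summands exceeds $8nD_0$. When they are truncated at this level, their sum has mean at most $nD_0(1+\ln(8nD_0))$. By Markov's inequality, $\ord_vG'\le C_dD_0\ln(2D_0)$ on a set of measure at least $3/4$. This set is compact open, and it meets some $\Sigma+w_j$ in measure at least $1/(4J)\ge\mu/8$. The series $G(T)=G'(\underline T+[w_j]T_d,T_d)$ has the required properties.
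\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $S$ is a patch and that $\sigma(v^{-1}(\Sigma))\le C|\Sigma|$ for all measurable $\Sigma\subset\OO^n$. This is where curvature is used. For the paraboloid we may take $C=1$. The sphere is covered by $d$ patches on which $v=\underline\xi/\xi_d$ is at most two-to-one, with Jacobian $j\xi_d^{-n-2}$, so we may take $C=2$. The constants below depend only on $C$, $\delta$, $d$ and the exponents.

Let $p>2d/(d-1)$ and $\|f\|_p=1$, and let $E$ be finite. Apply Lemma \ref{poly} to $\OO^n$, then to what remains, and so on. Up to a null set, this divides $\OO^n$ into sets $\Sigma_i$ with $|\Sigma_i|\le\mu_i\le(7/8)^i$, where $\mu_i$ is the measure that remains before step $i\ge0$. Theorem \ref{key} and H\"older's inequality give, for small $\varepsilon>0$,
\[\|\widehat{fd\sigma}\|_{\ell^2(E)}\lesssim\sum_i(|E|/\mu_i)^{\frac1{2d}+\varepsilon}\mu_i^{\frac12-\frac1p}\lesssim|E|^{\frac1{2d}+\varepsilon},\]
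because $\frac12-\frac1p>\frac1{2d}$. If $|\widehat{fd\sigma}|\ge\lambda$ on $E$, it follows that $|E|^{\frac{d-1}{2d}-\varepsilon}\lesssim1/\lambda$. Since $|\widehat{fd\sigma}|\lesssim1$, summing over dyadic $\lambda$ gives $R^*(p\to r)\lesssim1$ for all $r>2d/(d-1)$. Interpolation with $R^*(1\to\infty)\le1$ gives the range (\ref{range}).
\end{proof}

\section{Construction of an auxiliary hypersurface}\label{aux}

We now begin the proof of Theorem \ref{key}, with $E$ and $\Omega$ non-empty. Fix an odd integer $m=2l+1$ such that $t^mE=0$, the set $\Omega$ is a union of residue classes of $S_P$ modulo $t^m$, and $q^{l-2}>D$. After averaging $f$ over these classes, the hypotheses and the conclusion depend only on $P$ modulo $t^m$.

We may therefore take $P$ to be a general polynomial of degree $\delta$ with coefficients in $\F_q[t]$. The affine variety $Y=\{P=0\}$ is then smooth and geometrically irreducible, its Gauss map is not constant, $0\notin Y$, and $cY\ne Y$ for $c\in\F_q\setminus\{0,1\}$.

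\subsection{The frequencies}
Choose a set $A\subset Y(\OO)$ with three algebraic points in each residue class modulo $t^m$ that meets $\Omega$. Choose also vectors in $\F_q[t]^d$ that reduce to an $\F_q$-basis of $(\OO/t^m)^d$. Let $\Lambda$ be the $\F_q$-span of all these points. For a general choice,
\begin{equation}\label{general}
A\mbox{ is linearly independent over }\F_q,\qquad \Lambda\cap Y=A.
\end{equation}
Indeed, the allowed choices are Zariski dense, so it suffices to see that no other linear combination lies on $Y$ identically. This is clear if the combination involves one of the extra vectors, or at most one point of $A$. If it involved two points of $A$, differentiation would show that the Gauss map is constant.

A \emph{cap} is a congruence class of $A$ modulo $t^{l+1}$. For $\alpha\in A$ and $y\in(t^{-m}\OO/\OO)^n$, consider the line
\[\ell_{y,\alpha}(T)=(e(y)+[v(\alpha)]T,\,T).\]
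The series $G\circ\ell_{y,\alpha}$ is a unit times a monic polynomial of degree at most $D$ with roots in the open unit disc. Choose $\tau_m<\tau'<\tau<\tau_{m+1}$ so that none of these finitely many roots lies in the annulus $\tau'\le|T|\le\tau$. Let $\D,u,\phi,\rho$ be as in Lemma \ref{AS}, and let $N(y,\alpha)\le D$ be the number of roots in $\D$.

Put $\eta=\tau^{q^{l-1}}$, and write $g\simeq g'$ if $\sup|g/g'-1|<1$. Since $\tau'>\tau^q$, on the annulus we have
\begin{equation}\label{annulus}
|G\circ\ell_{y,\alpha}|\ge\tau'^D>\eta,\qquad G\circ\ell_{y,\alpha}\simeq c_{y,\alpha}T^{N(y,\alpha)},\qquad u\simeq c'T^{q^m}
\end{equation}
for some constants $c_{y,\alpha}$ and $c'$. Let $\rho'<\rho$ be the value of $|u|$ on $|T|=\tau'$.

For $T\in\D$ and $w\in t^{l-1}\OO$ we have $|[w]T|\le\eta$. By Rouch\'e's theorem, $N(y,\alpha)=N(y,B)$ therefore depends only on $y$ and the cap $B$ of $\alpha$. Also, $u([t^{l-1}]\D)$ has radius $q^{1-l}\rho>q^{m/2}$. Hence
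\begin{equation}\label{close}
T\in\D,\ |u(T)|\le q^{m/2}\quad\Longrightarrow\quad T\mbox{ is within }\eta\mbox{ of a point of }e(t^{-m}\OO).
\end{equation}

\subsection{The hypersurface}
Let $\GG$ be the affine variety of pairs $(u,z)$, where $u\in\A^d$, the map $\lambda\mapsto z_\lambda$ is $\F_q$-linear on $\Lambda$, and
\[z_\lambda^q-z_\lambda=u\cdot\lambda\qquad(\lambda\in\Lambda).\]
It is a connected \'etale cover of $\A^d$ of degree $|\Lambda|$. The formulas
\[u_i=u(T_i),\qquad z_\lambda=\sum_i\phi([\lambda_i]T_i)\]
map $\D^d$ to $\GG_\rho=\{|u|\le\rho\}\subset\GG$. This is an additive map between finite \'etale covers of a polydisc. It sends $e(x)$ to the point with $u=0$ and $z_\lambda=\res(x\cdot\lambda)$. As $\Lambda$ maps onto $(\OO/t^m)^d$, its kernel is trivial. So it identifies $\D^d$ with a connected component of $\GG_\rho$, and $E$ with a finite subset of $\GG$.

Let $\tilde G$ equal $G$ on $\D^d$ and $1$ on the rest of $\GG_\rho$. Regular functions are dense among the analytic functions on $\GG_\rho$, because $\GG$ is finite over $\A^d$. So there is a regular function $G_0$ with algebraic coefficients that vanishes on $E$ and satisfies $|G_0-\tilde G|\le\eta$ on $\GG_\rho$.

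Choose generators $I_1,\dots,I_\nu$ of the ideal of $E$, with algebraic coefficients, that span the $1$-jets at every point outside $E$. Scale them so that $|I_i|\le\eta$ on $\GG_\rho$. Choose an algebraic $w$ with $\rho'<|w|<\rho$, and a large integer $M$. Put
\[h_i=h_i'+h_i''t,\]
where the $h_i',h_i''\in\mathbf k$ are algebraically independent over $\F_q$. Define
\[G_h=G_0+\sum h_iI_i,\qquad X=\{G_h=(u_d/w)^M\}\subset\GG.\]
We still have $|G_h-\tilde G|\le\eta$ on $\GG_\rho$. By Bertini's theorem, $X$ is smooth and geometrically irreducible. It contains $E$, and its tangent space at each point of $E$ is generic. Finally, put
\[U=X\times Y,\qquad\LL=\LL(u\cdot\xi).\]
Let $K_0\subset\mathbf C$ be a finite extension of $\bar\F_q(t)$ containing $t^{1/2}$ and all the algebraic elements chosen in this section. Then $U$ is a smooth affine variety of dimension $2n$ over $\KK=\mathbf kK_0$.

\subsection{Charts and boxes}
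For each $j\in A\sqcup E$ we give an open neighbourhood $W_j$ of $j$ in $Y$ or $X$, with \'etale coordinates $a$ that vanish only at $j$. Let $U_j\subset U$ be the preimage of $W_j$. We also give a finite map $\pi_j=(\mathrm{pr},b):U_j\to W_j\times\A^n$ and a function $z_j$ such that
\begin{equation}\label{chart}
u\cdot\xi=a\cdot b+z_j^q-z_j.
\end{equation}
Let $\epsilon_j$ be a radius such that $a$ has an analytic inverse through $j$ on $|a|\le\epsilon_j$. The \emph{box} $\BB_j$ is the preimage under $\pi_j$ of the product of that polydisc with $\{|b|\le1/\epsilon_j\}$.

Let $x\in E$. Take \'etale coordinates $a$ on $X$ at $x$, and write $u=\sum a_iw_i$ with vector-valued functions $w_i$. Put $b_i=w_i\cdot\xi$ and $z_x=0$. Over $x$, the map $b$ projects $Y$ along the generic conormal direction of $X$. So $\pi_x$ is finite of degree $\delta$ if $W_x$ is small enough. Take $\epsilon_x\in q^{\mathbb Z}$ so small that $|u_d|\le\rho'$ on $\BB_x$.

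Let $\alpha\in A$. Write $P(\xi)=\sum(\xi_i-\alpha_i)P_i(\xi)$ with integral polynomials $P_i$, and put
\[a=\underline\xi-\underline\alpha,\qquad b_i=u_i-u_dP_i(\xi)/P_d(\xi),\qquad\epsilon_\alpha=q^{-m/2}.\]
Then (\ref{chart}) holds with the coordinate $z_\alpha$ of $\GG$, and Hensel's lemma gives the inverse of $a$. For large $M$, the norm of $(u_d/w)^M-G_h$ from $\GG$ to $\A^d$ has leading form $(u_d/w)^{M|\Lambda|}$. Hence $\pi_\alpha$ is finite of degree $M|\Lambda|$.

A point of a box is \emph{near} if $|u_d|\le\rho'$, and \emph{far} otherwise. The \emph{central fibre} of $\BB_\alpha$ is $\pi_\alpha^{-1}(\alpha,0)$. Its points are always counted with multiplicity.

\begin{lemma}\label{boxes}
If $M$ is large, the following hold for every $\alpha\in A$.
\begin{enumerate}
\item We have $|u|\le\rho$ on $\BB_\alpha$.
\item The near points of the central fibre consist of $N(y,\alpha)$ points on each line $\ell_{y,\alpha}$.
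\item The values of $u_d$ at the far points of $\BB_\alpha$ lie in finitely many closed discs disjoint from $\{|u_d|\le\rho'\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\BB_\alpha$ we have $|u|\le\max(q^{m/2},|u_d|)$, and $q^{m/2}\le\rho$. The function $G_h$ grows at most polynomially in $|u|$, and $|w|<\rho$. So for large $M$, the equation of $X$ has no solution in the box with $|u_d|>\rho$. This proves (1).

For large $M$ we have $|u_d/w|^M\le\eta$ when $|u_d|\le\rho'$. So $|\tilde G|\le\eta$ at a near point, and the point lies in $\D^d$. Within $\D^d$, the curve $\underline u=u_dv(\alpha)$ is the disjoint union of the lines $\ell_{y,\alpha}$. Now (2) follows from (\ref{annulus}) and Rouch\'e's theorem on $|T|\le\tau'$.

At a far point outside $\D^d$ we have $u_d^M\simeq w^M$. Consider a far point $T\in\D^d$. Then $T_d$ lies in the annulus. Since $|P_i/P_d-v_i(\alpha)|\le q^{-m/2}$ and $\rho<q^m$, we have $|\underline u-u_dv(\alpha)|\le q^{m/2}$. By (\ref{close}), $T$ is within $\eta$ of $\ell_{y,\alpha}(T_d)$ for some $y$. Thus (\ref{annulus}) gives $(u_d/w)^M\simeq c_{y,\alpha}T_d^{N(y,\alpha)}$, and hence
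\[u_d^{Mq^m-N(y,\alpha)}\simeq\mbox{a non-zero constant depending only on }y,\alpha.\]
In both cases $u_d$ lies in finitely many closed discs that do not contain $0$. The absolute value is constant on each such disc, which proves (3).
\end{proof}

Let $\alpha$ and $\beta$ lie in the same cap $B$. If $|u_d|\le\rho$ and $|\underline u-u_dv(\alpha)|\le q^{m/2}$, then $|u\cdot(\beta-\alpha)|\le q^{-1/2}$. This holds because $|\beta-\alpha|\le q^{-l-1}$ and $|(v(\alpha),1)\cdot(\beta-\alpha)|\le q^{-2l-2}$. So at each point of $\BB_\alpha$, the value of $z_\beta-z_\alpha$ is within $q^{-1/2}$ of an element $c_\beta\in\F_q$. We call the function $c:B\to\F_q$, taken modulo constants, the \emph{pattern} of the point. We need two facts about patterns.

\begin{itemize}
\item[(P1)] On the line $\ell_{y,\alpha}$, the pattern is $c_\beta=\res(y\cdot\underline\beta)$. Indeed, the pattern is constant along the line, and this is its value at $T=0$.
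\item[(P2)] Each pattern occurs at exactly $M|\Lambda|q^{1-|B|}$ points of the central fibre.
\end{itemize}
To see (P2), consider the curve $\underline u=u_dv(\alpha)$ in $\GG_\rho$. Its part with a given pattern is finite \'etale over the disc $|u_d|\le\rho$. Counting over $u_d=0$ and using (\ref{general}), we find that the degree is $|\Lambda|q^{1-|B|}$. Since $|G_h|\le1<(\rho/|w|)^M$, Rouch\'e's theorem applied to the norm of $(u_d/w)^M-G_h$ gives (P2).

A family $\Theta$ of subsets $\Theta_j\subset\BB_j$ is \emph{separated} if there is a regular function $F$ on $U$ with $\sup_{\BB_j}|F-1_{\Theta_j}|<1$ for every $j$. Raising $F$ to a high power of $p_0$ makes these suprema as small as we wish.

\begin{lemma}\label{sep}
The far points form a separated family. So do the far points with a given pattern $c$ in the boxes $\BB_\alpha$, $\alpha\in B$, for any cap $B$.
\end{lemma}

\begin{proof}
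For the first family, Lemma \ref{boxes} and Runge's theorem give a polynomial $F$ in $u_d$. For the second, fix $\alpha\in B$ and normalize $c_\alpha=0$. On the boxes of $B$, the function
\[\prod_{\beta\in B}\big(1-(z_\beta-z_\alpha-c_\beta)^{q-1}\big)\]
approximates the characteristic function of the pattern. Runge's theorem in each coordinate gives a polynomial in $\xi$ that is close to $1$ on these boxes and arbitrarily small on the boxes of the other caps. Multiply by that polynomial, and then by a high power of $F$.
\end{proof}

\section{Positivity of the intersection matrix}\label{pos}

For $j\in A\sqcup E$, let $Z_j$ be the fibre of $U$ over $j$. Thus $Z_\alpha=X\times\{\alpha\}$ and $Z_x=\{x\}\times Y$. The function $z_j$ trivializes $\LL$ on $Z_j$. Let $\theta_j\in H_c^{2n}(U,\LL)$ be the extension by zero of $\pi_j^*\theta$. By Lemma \ref{flat}, its image in $H^{2n}(U,\LL)$ is $(-1)^n[Z_j]$.

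Put $Q_{ij}=\langle\theta_i,[Z_j]\rangle$, where $[Z_j]$ is now taken with coefficients $\LL^{-1}$. Distinct cycles of the same kind are disjoint. The cycles $Z_\alpha$ and $Z_x$ meet transversally at the single point $(x,\alpha)$, where $z_\alpha-z_x=\res(x\cdot\alpha)$. With the appropriate sign convention for $\LL$, we obtain
\begin{equation}\label{Q}
Q_{\alpha\beta}=M|\Lambda|1_{\alpha=\beta},\qquad Q_{xx'}=\delta\,1_{x=x'},\qquad Q_{\alpha x}=\overline{Q_{x\alpha}}=(-1)^n\chi(x\cdot\alpha).
\end{equation}
We take $M>|A||E|$, so that $Q$ and all its Galois conjugates are positive definite.

Let $\Qn$ be the matrix with the same entries as $Q$, except that its $A\times A$ block is block diagonal, with
\begin{equation}\label{Qnear}
(\Qn)_{\alpha\beta}=\sum_yN(y,B)\,\chi\big(y\cdot(\underline\alpha-\underline\beta)\big)\qquad\mbox{for }\alpha,\beta\mbox{ in a cap }B.
\end{equation}
Put $\Qf=Q-\Qn$.

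\begin{theorem}\label{positive}
The matrix $\Qn$ is positive semidefinite.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{key}]
Let $A_0\subset A$ contain one point of each residue class modulo $t^m$. Taking the Schur complement of the block $\delta I$ in $\Qn$ gives
\[\sum_{x\in E}\Big|\sum_{\alpha\in A_0}\chi(-x\cdot\alpha)f(\alpha)\Big|^2\le\delta\sum_B\sum_yN(y,B)\Big|\sum_{\alpha\in A_0\cap B}\chi(-y\cdot\underline\alpha)f(\alpha)\Big|^2.\]
The vectors $\underline\alpha$ with $\alpha\in A_0\cap B$ are distinct modulo $t^m$, and $N(y,B)\le D$. By Plancherel's theorem, the right side is at most $\delta Dq^{mn}\sum_{A_0}|f|^2$. Each residue class has measure $q^{-mn}$, so this is the required estimate.
\end{proof}

It remains to prove Theorem \ref{positive}.

\subsection{The matrix $\Qf$ as a matrix of intersection numbers}
Let $C$ be the smooth projective curve over $\mathbf k$ with function field $\KK$. Our absolute value defines a point $\mathfrak p\in C$, with uniformizer $\varpi$.

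We extend each chart over $C$. Choose a divisor $\Delta_j$ such that, at every point of $C$, the map $a$ has an analytic inverse through $j$ on the polydisc of integral points of $\OO_C(-\Delta_j)^n$. At $\mathfrak p$ we take this to be the polydisc of radius $\epsilon_j$. Such a divisor exists because radius one works at all but finitely many points.

The normalization of the total space of $\OO_C(-\Delta_j)^n$ in $W_j$ is then \'etale over that total space along the closure of $j$. Let $\mathcal W_j$ be a small Zariski neighbourhood of this closure. Let $\VV_j$ be the normalization in $U$ of the total space of $\OO_C(\Delta_j)^n$ over $\mathcal W_j$, with $b$ as fibre coordinate. The generic fibre of $f_j:\VV_j\to C$ is open in $U_j$. Since $a\cdot b$ is regular on $\VV_j$, the sheaf $\LL$ extends to $\VV_j$. The construction of $\theta$ works over $C$, and extends $\theta_j$ to a class
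\[\tilde\theta_j\in H^{2n}_c(\VV_j,\LL).\]

The $\mathfrak p$-integral points of $\VV_j$ lie in $\BB_j$. Since $\VV_j$ is normal, a regular function on $U$ that is bounded by $1$ on $\BB_j$ is regular along the fibre $\VV_{j,\mathfrak p}$. Let $\Theta$ be separated by $F$, with error at most $|\varpi|$. Then $F$ is idempotent modulo $\varpi$. It therefore cuts out an open and closed part of $\VV_{j,\mathfrak p}$, which we again call $\Theta_j$.

The restriction of $\tilde\theta_j$ to $\Theta_j$ lies in the stalk of $R^{2n}f_{j!}\LL$ at $\mathfrak p$. Let $\theta_{j,\Theta}\in H_c^{2n}(U,\LL)$ be its image under the specialization map to the geometric generic stalk, and put
\[Q[\Theta]_{ij}=\langle\theta_{i,\Theta},[Z_j]\rangle.\]

\begin{lemma}\label{entries}
Let $\Theta$ be a separated family of far points. Then $Q[\Theta]_{ij}=0$ unless $i=\alpha$ and $j=\beta$ lie in the same cap. In that case $Q[\Theta]_{\alpha\beta}$ is the sum of $\psi(c_\alpha-c_\beta)$ over the points of $\Theta_\alpha$ in the central fibre, where $c$ is the pattern of the point.
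\end{lemma}

\begin{proof}
The boxes $\BB_x$ have no far points, so let $i=\alpha$. The closure of $Z_j$ in $\VV_\alpha$ is flat over $C$, and the trace map commutes with specialization. We may therefore compute on the fibre at $\mathfrak p$. The closure of $Z_x$ misses $\Theta_\alpha$, because $u_d=0$ on it. The closure of $Z_\beta$ misses $\VV_{\alpha,\mathfrak p}$ if $\beta$ lies in another cap.

Let $\beta$ lie in the cap of $\alpha$. Then $|a(\beta)|<\epsilon_\alpha$, so $\alpha$ and $\beta$ have the same reduction in $\mathcal W_\alpha$. Hence the special fibre of the closure of $Z_\beta$ is finite over $\{a=0\}$, where $\theta$ has trace one. On its part in $\Theta_\alpha$ with pattern $c$, the two trivializations of $\LL$ differ by $\psi(c_\alpha-c_\beta)$. The degree of this part is the degree of the corresponding open and closed piece of $\BB_\alpha$ over the polydisc. That piece is finite and flat over the polydisc, so its degree can be counted on the central fibre.
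\end{proof}

By (P2), the sum of $\psi(c_\alpha-c_\beta)$ over the whole central fibre is $Q_{\alpha\beta}$. By (P1) and Lemma \ref{boxes}, the sum over its near points is (\ref{Qnear}). So the family of all far points has matrix $\Qf$, and its complement has matrix $\Qn$.

Call a pattern $c$ on a cap $B$ \emph{irregular} if $\psi(c_\beta)\ne\psi(c_{\beta'})$ for some $\beta\equiv\beta'\pmod{t^m}$. By (P1), no near point of a central fibre has an irregular pattern. For such $c$, the second family of Lemma \ref{sep} therefore has the rank one matrix
\begin{equation}\label{rankone}
Q_c=M|\Lambda|q^{1-|B|}\,\mathbf e_c\mathbf e_c^*,
\end{equation}
where $\mathbf e_c$ has entries $\psi(c_\beta)$ on $B$ and is zero elsewhere.

\subsection{Invariant classes}
Let $N\ge1$ and $k_1,\dots,k_N\in\F_{p_0}^*$. Applying automorphisms of $\mathbf k$ over $\bar\F_q$, we make $N$ copies of $U$, its charts and its separating functions, in such a way that all the parameters $h_i',h_i''$ of all the copies are algebraically independent. On the $i$th copy we use the character $\psi^{k_i}$. This replaces each matrix by a Galois conjugate, which we mark with a superscript $(i)$.

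Let $\mathbf U$ be the product of the copies over $\KK$, with the product sheaf, still written $\LL$. For $\mathbf j\in(A\sqcup E)^N$, let $Z_{\mathbf j}$, $\VV_{\mathbf j}$ and $\tilde\theta_{\mathbf j}$ be the corresponding products, taken over $C$ for the last two.

\begin{lemma}\label{inv}
Every pure, Galois invariant class in $H^{2nN}(\mathbf U,\LL^{-1})$ is a linear combination of the classes $[Z_{\mathbf j}]$.
\end{lemma}

\begin{proof}
The variety $\mathbf U$ is defined over $K_0(h)$, where $h$ lists all the parameters $h_i$. We claim that the absolute Galois group of $\KK$ maps onto that of $K_0(h)$. Take an irreducible variety over $\bar\F_q$ whose function field is a finite separable extension of $K_0(h)$. Each equation $h_i=h_i'+h_i''t$ cuts out the preimage of a generic line under the dominant map $(t,h_i)$ to $\A^2$. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jo}, these successive sections are geometrically irreducible. This proves the claim.

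We now regard the $h_i$ as variables over $\bar K_0$. For one factor, let $\mathcal T$ be the variety of triples $(h,x,\xi)$ with $x\in X_h$ and $\xi\in Y$, where we require $X_h$ to be smooth at $x$ if $x\in E$. It is smooth. By Lemma \ref{fixed} and the K\"unneth formula, it suffices to show that $H^i(\mathcal T,\LL^{-1})$ vanishes for $i<2n$, and that for $i=2n$ it is spanned by the classes of the loci $\{\xi=\alpha\}$, $\alpha\in A$, and $\{x=x_0\}$, $x_0\in E$.

The latter loci are disjoint, smooth and irreducible, of codimension $n$. Their complement is an affine space bundle over $(\GG\setminus E)\times Y$. As $E$ has codimension $n+1$ in $\GG$, this complement has the same cohomology as $\GG\times Y$ in degrees up to $2n$. Finally,
\[H_c^*(\GG\times Y,\LL)=\bigoplus_{\lambda\in\Lambda}H_c^*\big(\A^d\times Y,\LL(u\cdot(\xi-\lambda))\big).\]
Integrating in $u$, we see that a summand vanishes unless $\lambda\in\Lambda\cap Y=A$. In that case it is one-dimensional, lies in degree $2d$, and is detected on the fibre $\xi=\lambda$. By duality, $H^*(\GG\times Y,\LL^{-1})$ lies in degree $2n$ and is spanned by the classes of $\GG\times\{\alpha\}$. The Gysin sequence completes the proof.
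\end{proof}

\subsection{Application of the hard Lefschetz theorem}
Fix an irregular pattern $c$, and put
\begin{align*}
\mathbf Q&=\bigotimes_iQ^{(i)},\qquad\mathbf R'=\bigotimes_iQ_c^{(i)},\\
\mathbf R&=\bigotimes_i\Qf^{(i)}+\sum_i\Qf^{(1)}\otimes\dots\otimes\Qn^{(i)}\otimes\dots\otimes\Qf^{(N)}.
\end{align*}

\begin{lemma}\label{det}
There is a constant $C_1$, independent of $N$, such that $s_0\mathbf Q+\mathbf R+s_1\mathbf R'$ is invertible for all rational $s_0\ge C_1N$ and $0<s_1\le1$.
\end{lemma}

\begin{proof}
Let $F$ and $F'$ separate the two families of Lemma \ref{sep}, with errors at most $|\varpi|$. Choose generators of the coordinate ring of $U$ that are bounded by $|\varpi|$ on every box. All these functions are sections of $\OO_C(\Delta)$ on every $\VV_j$, for some effective divisor $\Delta$ not containing $\mathfrak p$. We take $\deg\Delta\ge2g+2$, where $g$ is the genus of $C$.

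Let $\boldsymbol\Delta$ be the sum of the $N$ copies of $\Delta$, and let $H_0=H^0(C,\boldsymbol\Delta-\mathfrak p)$, which has no base points. Consider two linear systems on $\mathbf U$.
\begin{itemize}
\item $H$ is spanned by $H_0$, the chosen generators of all the copies, and the $N$ products $\prod_{i\ne i_0}F^{(i)}$.
\item $H'$ is spanned by $H_0$ and $\prod_iF'^{(i)}$.
\end{itemize}
Let $V$ be the closure of $\mathbf U$ in $C\times\mathbb P(H)\times\mathbb P(H')$. It is a projective variety over $\mathbf k$ of dimension $2nN+1$, and $\mathbf U$ is open in its generic fibre.

Let $\Theta_{\mathbf j}$ be the part of $\VV_{\mathbf j,\mathfrak p}$ where at most one of the idempotents $F^{(i)}$ vanishes. Let $\Theta'_{\mathbf j}$ be the part where none of the $F'^{(i)}$ vanishes. Both are Cartier divisors. On $\VV_{\mathbf j}$, the two systems generate the invertible sheaves $\OO_C(\boldsymbol\Delta-\mathfrak p)(\Theta_{\mathbf j})$ and $\OO_C(\boldsymbol\Delta-\mathfrak p)(\Theta'_{\mathbf j})$. They therefore define a birational morphism $g_{\mathbf j}:\VV_{\mathbf j}\to V$.

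Let $\mathfrak f$ be the class of a fibre over $C$, let $L_H$ and $L_{H'}$ be the hyperplane classes, and put
\[L=L_H+s_1L_{H'}+\big(s_0-(1+s_1)(N\deg\Delta-1)\big)\mathfrak f.\]
With $C_1=2\deg\Delta$, this class is ample on $V$, and
\begin{equation}\label{pull}
g_{\mathbf j}^*L=s_0\mathfrak f+[\Theta_{\mathbf j}]+s_1[\Theta'_{\mathbf j}].
\end{equation}

Factor $g_{\mathbf j}$ as an open immersion followed by a proper birational map. Then (D) gives a morphism $\kappa_{\mathbf j}:Rg_{\mathbf j!}\LL\to IC_V$ that is the identity on the generic fibre of $\VV_{\mathbf j}$. By adjunction, over $\mathbf U$ it is the natural map from the extension by zero. Put
\[\gamma_{\mathbf j}=\kappa_{\mathbf j}(\tilde\theta_{\mathbf j})\in IH^{2nN}(V,\LL).\]
This class restricts on $\mathbf U$ to $\pm[Z_{\mathbf j}]$. These restrictions are linearly independent, because their matrix of pairings with the classes $\theta$ for the inverse characters is $\pm\bar{\mathbf Q}$. So the $\gamma_{\mathbf j}$ are linearly independent.

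Let $\omega\in IH^{2nN}(V,\LL^{-1})$. Through $\kappa_{\mathbf j}$ and duality, it defines a morphism $Rf_{\mathbf j!}\LL\to\bar{\mathbb Q}_\ell[-2nN]$ on $C$. On the geometric generic stalk, this morphism is the pairing with $\omega|_{\mathbf U}$. It commutes with specialization and with the Gysin map of the point $\mathfrak p$. The Gysin map sends the restriction of $\tilde\theta_{\mathbf j}$ to $\Theta_{\mathbf j}$ to the class $[\Theta_{\mathbf j}]\cup\tilde\theta_{\mathbf j}$. The same holds for $\Theta'_{\mathbf j}$ and for the whole fibre. Hence (\ref{pull}) gives
\begin{equation}\label{pair}
\langle L\gamma_{\mathbf j},\omega\rangle=\big\langle s_0\theta_{\mathbf j}+\theta_{\mathbf j,\Theta}+s_1\theta_{\mathbf j,\Theta'},\ \omega|_{\mathbf U}\big\rangle.
\end{equation}

The class $\omega|_{\mathbf U}$ is pure and Galois invariant, so by Lemma \ref{inv} it is a combination of the $[Z_{\mathbf j'}]$. By the K\"unneth formula, the right side of (\ref{pair}), with $[Z_{\mathbf j'}]$ in place of $\omega|_{\mathbf U}$, is the $(\mathbf j,\mathbf j')$ entry of $s_0\mathbf Q+\mathbf R+s_1\mathbf R'$. A non-zero left null vector of this matrix would thus give a non-zero combination $\gamma$ of the $\gamma_{\mathbf j}$ with $\langle L\gamma,\omega\rangle=0$ for every $\omega$. Poincar\'e duality would give $L\gamma=0$, contrary to (HL).
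\end{proof}

\subsection{Proof of Theorem \ref{positive}}
Suppose that $\Qn$ is not positive semidefinite. Then there is a vector $\mathbf v\ne0$ with
\[\Qf\mathbf v=\lambda Q\mathbf v,\qquad\lambda>1.\]
Since $\Qf$ is supported on $A\times A$, we have $\mathbf v_\alpha\ne0$ for some $\alpha\in A$. Let $B$ be the cap of $\alpha$, and let $\beta,\beta'$ be the other two points of $A$ congruent to $\alpha$ modulo $t^m$.

Choose $c$ on $B\setminus\{\alpha\}$ with $\psi(c_\beta)\ne\psi(c_{\beta'})$, and then choose $c_\alpha$ so that $\mathbf e_c^*\mathbf v\ne0$. The pattern $c$ is irregular. Let $\mathbf v_0$ be the difference of the basis vectors at $\beta$ and $\beta'$. By (\ref{Q}) and (\ref{Qnear}), every Galois conjugate of $\Qn$ kills $\mathbf v_0$. No Galois conjugate of $\mathbf e_c$ is orthogonal to $\mathbf v_0$.

Take $N=(p_0-1)N'$, and let each element of $\F_{p_0}^*$ occur $N'$ times among the $k_i$. Galois conjugation then only permutes the tensor factors. As $\mathbf R'$ has rank one, it follows that
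\[\det(s_0\mathbf Q+\mathbf R+s_1\mathbf R')=d_0(s_0)+s_1d_1(s_0),\]
where the polynomials $d_0$ and $d_1$ have rational coefficients.

Form the tensor with the factor $\mathbf v$ where $k_i=1$, and the factor $\mathbf v_0$ elsewhere. It is an eigenvector of $\mathbf Q^{-1}\mathbf R$ with eigenvalue $-s_*$, where
\[s_*=\lambda^{N'-1}\big(N'(\lambda-1)-\lambda\big).\]
Fix $N'$ so large that $s_*>C_1N$.

By (\ref{rankone}), we can write $\mathbf R'=\mathbf e\mathbf e^*$, and our eigenvector is not orthogonal to $\mathbf e$. Diagonalize the Hermitian matrix $\mathbf R$ with respect to the positive definite matrix $\mathbf Q$. This gives
\[\frac{d_1(s_0)}{d_0(s_0)}=\mathbf e^*(s_0\mathbf Q+\mathbf R)^{-1}\mathbf e=\frac{c_*}{s_0-s_*}+O(1)\qquad\mbox{as }s_0\to s_*,\]
with $c_*>0$. Take a rational $s_0\ge C_1N$ slightly below $s_*$. Then $s_1=-d_0(s_0)/d_1(s_0)$ is a rational number in $(0,1)$, and the determinant vanishes at $(s_0,s_1)$. This contradicts Lemma \ref{det}. Theorem \ref{positive} follows, and with it Theorems \ref{key} and \ref{main}. \qed

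\end{document}
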